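# Sharp character bounds and cutoff for finite classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite classical group with natural module of dimension $n$, and let $s$ be the codimension of the largest eigenspace of a noncentral element $g$. We prove that the random walk generated by the conjugacy class of $g$ has mixing time $n/s+O(1)$, uniformly in the field and the class. Hence, on finite simple groups of Lie type, every sequence of conjugacy class walks with diverging mixing time has cutoff. The proof rests on the bound $|\chi(g)|\le\chi(1)^{1-s/(n+C)}$ for $s\le n/50$, which is optimal up to the absolute constant $C$. We also prove a version for Brauer characters. The main tool is the Gurevich–Howe rank of a representation.

## 1. Introduction

Let $G$ be $\mathrm{SL}_n(q)$, $\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$, or an orthogonal group $\Omega_n(q)$ of any type, with $n$ even if $q$ is even in the orthogonal case. Its natural module is $V=F^n$, where $F=\mathbb F_{q^2}$ for unitary groups and $F=\mathbb F_q$ otherwise. The *support* $\operatorname{supp}(g)$ is the codimension of the largest eigenspace of $g$ on $V\otimes\bar F$.

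For noncentral $g$, let $t_{\rm mix}(\varepsilon)$ be the least $t$ such that the product of $t$ independent uniform conjugates of $g$ is within total variation distance $\varepsilon$ of uniform. A sequence of walks has *cutoff* if $t_{\rm mix}(\varepsilon)/t_{\rm mix}(1-\varepsilon)\to1$ for every $\varepsilon\in(0,1)$.

### Previous results

For symmetric groups, sharp character bounds and cutoff are known for large families of classes [DS, LaS, BS, OTT]. For classical groups, the best results known to us are the following.

* Hildebrand [Hi] proved cutoff at time $n$ for transvections in $\mathrm{SL}_n(q)$. He [He] treated a related walk on symplectic forms.
* Larsen and Tiep [LT, Theorem 5.5] proved, for all quasisimple classical groups and all irreducible $\chi$, that
$$|\chi(g)|\le\chi(1)^{1-c\operatorname{supp}(g)/n}\tag{1}$$
with a very small absolute constant $c>0$. They deduced $t_{\rm mix}=O(n/\operatorname{supp}(g))$, improving [Gl, LS1] and confirming conjectures of Lubotzky and Shalev. This gives the order of the mixing time, but neither its leading constant nor cutoff.
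* Optimal exponents are known for elements whose centralizer lies in a Levi subgroup, in good characteristic and up to a factor depending on $n$ [BLST, TT]. The paper [BLST] also has such a bound for Brauer characters of linear groups.
* Strong bounds for elements with small centralizer, and for characters of small level, are in [GLT].

### New results

There are absolute constants $C$ and $n_0$ such that Theorems 1, 2 and 4 hold for all $n\ge n_0$ and all $q$.

**Theorem 1.** *Let $\chi\in\operatorname{Irr}(G)$, $g\in G$ and $s=\operatorname{supp}(g)$.*

*(a) If $s\le n/50$, then $|\chi(g)|\le\chi(1)^{1-s/(n+C)}$.*

*(b) For every $s$, we have $|\chi(g)|\le\chi(1)^{1-s/(1000n)}$.*

Part (a) is false with $n-2$ in place of $n+C$. Indeed, the nontrivial constituent of the permutation character of $\mathrm{SL}_n(q)$ on lines has $\chi(1)=(q^n-q)/(q-1)$ and $\chi(g)\ge(q^{n-s}-q)/(q-1)$.

**Theorem 2.** *Let $g_1,\dots,g_m\in G$ each have support at most $n/50$, and put $S=\sum_i\operatorname{supp}(g_i)$. Let $\nu$ be the law of the product of independent uniform conjugates of the $g_i$. Then*
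$$1-q^{S+3-n}\le\|\nu-\mathrm{Unif}\|_{TV}\le q^{(n+C-S)/4}.$$
*If $S\ge2n+C$, then $\big||G|\nu(h)-1\big|\le q^{(2n+C-S)/4}$ for every $h\in G$.*

**Corollary 3.** *For every noncentral class of support $s$ in a quasisimple $G$ of any dimension, and for its image in $G/Z(G)$,*
$$t_{\rm mix}(\varepsilon)=n/s+O_\varepsilon(1).$$
*Every sequence of conjugacy class walks on finite simple groups of Lie type whose mixing time tends to infinity has cutoff, with a bounded window.*

**Theorem 4.** *Let $\ell\nmid q$ be a prime, $\varphi$ an irreducible $\ell$-Brauer character of $G$, and $g$ an $\ell'$-element of support $s$. Then*
$$|\varphi(g)|\le\varphi(1)^{1-\alpha s/n},\qquad \alpha=1-\frac{6s+7\log_2n}{n}.$$

For $s>n/50$ we do not determine the optimal exponent, nor the exact value of the mixing time, which is then bounded.

### Method

Gurevich and Howe [GH] restrict a representation of a symplectic group to the Siegel unipotent radical, whose characters are bilinear forms. They call the largest rank of a form that occurs the *rank* of the representation. For the representations built by their eta correspondence, forms of top rank account for almost all of the dimension, and the rank governs the degree.

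We prove statements of both kinds for arbitrary irreducible modules, without constructing or classifying them (Propositions 7 and 11). These are quantitative finite analogues of Howe's theorems over local fields on purity of rank and on restriction to a parabolic subgroup [Ho]. The rank also governs character ratios (Proposition 9). Comparing the two estimates gives the sharp exponent.

**Conventions.** Put $Q=q^2$ for linear and unitary groups, and $Q=q$ otherwise. Then $|G|\le Q^{n(n+1)/2}$. Implied constants are absolute, and $n$ is assumed large except in the proof of Corollary 3. Modules are over an algebraically closed field $K$ whose characteristic does not divide $q$.

## 2. Forms and rank

Suppose first that $G$ preserves a form; we call this the *formed case*. The form is linear in its first variable and satisfies $(w,v)=\kappa\overline{(v,w)}$, with $\kappa=\pm1$. A *$b$-space* is a totally singular subspace of dimension $b$. When $x,y$ span a totally singular subspace, define $\rho(x,y)\in G$ by
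$$\rho(x,y)v=v+(v,y)x-\kappa(v,x)y.$$

In the *linear case*, objects have two components, one in $V$ and one in $V^*$. A $b$-space is a pair $X=(X_1,X_2)$ of $b$-dimensional subspaces of $V$ and $V^*$ that annihilate each other, and $X^\perp=(X_2^\perp,X_1^\perp)$. Inclusions, sums, complements and linear maps are taken componentwise. For $x\in V$ and $y\in V^*$ with $y(x)=0$, put $\rho(x,y)v=v+y(v)x$.

In both cases $\rho$ is biadditive on each $b$-space, and $h\rho(x,y)h^{-1}=\rho(hx,hy)$. A *hyperplane* of a $b$-space is a $(b-1)$-space inside it.

Let $X$ be a $b$-space. Let $P_X$ be its stabilizer in $G$, and $U_X$ the subgroup acting trivially on $X$ and on $X^\perp/X$. Define three further subgroups:

* $E_X$ is generated by all $\rho(x,y)$ with $x,y\in X^\perp$.
* $R_X$ is generated by those with at least one of $x,y$ in $X$.
* $Z_X$ is generated by those with both in $X$.

Then $R_X\le U_X$, and $Z_X$ is central in both $E_X$ and $U_X$.

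Assume $b\le n/2-5$, and choose a complement $V_0$ to $X$ in $X^\perp$. We use the standard structure of parabolic subgroups [KL]. The pointwise stabilizer of $X$ is $U_X\rtimes G(V_0)$, where $G(V_0)$ is the quasisimple classical group of the same type on $V_0$. It has index at most $Q^{b^2}$ in $P_X$. The group $G(V_0)$ is generated by its elements $\rho(x,y)$, so it lies in $E_X$.

For $u\in U_X$ put $A_u=(u-1)|_{V_0}$. The homomorphism $u\mapsto A_u$ maps $R_X$, and hence $U_X$, onto $\operatorname{Hom}(V_0,X)$, a group of order $Q^{b(n-2b)}$. Its kernel on $U_X$ is $Z_X$, except for symplectic groups in characteristic 2, where it contains $Z_X$ with index $q^b$. Therefore
$$|U_X:Z_X|\le Q^{b(n-2b)+b},\qquad |P_X:E_X|\le Q^{b^2+b}.\tag{2}$$

**Lemma 5.** *Let $X$ be a hyperplane of a $b$-space $Y$, with $2\le b\le n/2-5$. Every $g\in G$ can be written as $p_1h_1\cdots p_mh_mp_{m+1}$ with $p_i\in P_Y$, $h_i\in E_X$ and $m\le2b$.*

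*Proof.* Call two $b$-spaces adjacent if they share a hyperplane. Let $Y'\ne Y$ be a $b$-space.

In the formed case, choose $y\in Y'\setminus Y$ and a hyperplane $H$ of $Y$ with $Y\cap Y'\subseteq H\subseteq y^\perp$. Then $H+\langle y\rangle$ is adjacent to $Y$ and has larger intersection with $Y'$.

In the linear case, suppose for instance that $Y_1\neq Y_1'$. Choose $y\in Y_1'\setminus Y_1$ and a hyperplane $H$ of $Y_1$ containing $Y_1\cap Y_1'$. Extend $(H+\langle y\rangle,\,Y_2\cap y^\perp)$ to a $b$-space. It is adjacent to $Y$, and its intersection with $Y'$ has larger total dimension.

So the adjacency graph has diameter at most $2b$. The group $P_Y$ is transitive on the hyperplanes of $Y$, and $E_X\supseteq G(V_0)$ is transitive on the $b$-spaces containing $X$. Hence every neighbour of $Y$ is $phY$ with $p\in P_Y$ and $h\in E_X$. By induction, $gY=p_1h_1\cdots p_mh_mY$ for some $m\le 2b$. ∎

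Fix a nontrivial additive character $\psi:F\to K^\times$ with $\psi(\bar a)=\psi(a)$. A character $\xi$ of $Z_X$ determines, and is determined by, the form $B$ on $X$ given by
$$\xi(\rho(ax,y))=\psi(aB(x,y))\qquad(a\in F).$$
In the formed case, $B$ is sesquilinear and $B(y,x)=-\kappa\overline{B(x,y)}$. In the linear case, $B$ is a pairing $X_1\times X_2\to F$, and $\operatorname{rad}B$ denotes the pair of its radicals. There are at most $Q^{b(b+1)/2}$ such forms. Restriction of characters corresponds to restriction of forms.

A $KG$-module $M$ is the direct sum of its $Z_X$-eigenspaces $M_B$. Following [GH], define $\operatorname{rk}M$ as the largest rank of a form $B$ with $M_B\ne0$, over all $b$ and all $b$-spaces $X$. The elements $\rho(x,y)$ generate $G$, so the only irreducible module of rank $0$ is trivial.

Restriction to a hyperplane preserves the rank of $B$ unless the hyperplane contains $\operatorname{rad}B$ (in one of the two components, in the linear case). This gives the following fact.

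**(H)** Restricting a form of rank $r$ on a $b$-space to a hyperplane lowers its rank by at most $2$. It lowers the rank for a proportion at most $2q^{r-b}$ of the hyperplanes.

Suppose $\operatorname{rk}M\ge k$ and $k<b\le n/2-5$. Then a form of rank at least $k$ occurs on every $b$-space. To see this, start with such a form on a $c$-space. If $c<b$, enlarge the space. If $c>b$, pass to a hyperplane: a degenerate form keeps its rank on some hyperplane, and a nondegenerate one has rank at least $c-2\ge k$ on every hyperplane. Repeat, and use the transitivity of $G$ on $b$-spaces.

## 3. Forms of low rank are rare

For subspaces of $M$ we use the metric $\delta(W,W')=\dim(W+W')-\dim(W\cap W')$. The next lemma is an averaged form of the principle that almost invariant subspaces are near invariant ones (see [KP]). Its proof is a standard submodularity argument.

**Lemma 6.** *If $M$ is irreducible and $W\subseteq M$ is a subspace, then*
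$$\min(\dim W,\operatorname{codim}W)\le\mathbb E_{g\in G}\,\delta(W,gW).$$

*Proof.* Put
$$\Phi(T)=\mathbb E_g\,\delta(T,gW)=\dim T+\dim W-2\,\mathbb E_g\dim(T\cap gW).$$
Then $\Phi(T+T')+\Phi(T\cap T')\le\Phi(T)+\Phi(T')$, so a sum of minimizers of $\Phi$ is a minimizer. The largest minimizer is $G$-invariant, hence is $0$ or $M$. Thus $\Phi(W)\ge\min(\Phi(0),\Phi(M))$. ∎

For a $b$-space $Y$, let $f_b(r)$ be the proportion of $\dim M$ contributed by forms on $Y$ of rank at most $r$.

**Proposition 7.** *Let $M$ be irreducible with $\operatorname{rk}M\ge k$, and let $2\le b\le n/2-5$. Put $\gamma=8b\,q^{k+1-b}$. Then $f_b(k-j)\le\gamma^{\lceil j/2\rceil}$ for all $j\ge1$.*

*Proof.* We may assume $\gamma<1$, so that $b>k$. Write $f=f_b$ and fix $r<k$. By the last paragraph of Section 2, $f(r)<1$.

Let $X$ be a hyperplane of $Y$. With $B$ running over forms on $Y$, set
$$W=\bigoplus_{\operatorname{rank}B\le r}M_B\ \subseteq\ W'=\bigoplus_{\operatorname{rank}(B|_X)\le r}M_B.$$
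Then $W$ is $P_Y$-invariant and $W'$ is $E_X$-invariant. The number $\eta=\dim W'-\dim W$ does not depend on $X$. Averaging over $X$ and using (H) gives
$$\eta\le2q^{r+2-b}\,\big(f(r+2)-f(r)\big)\dim M.$$

For $h\in E_X$ we have $hW\subseteq W'$, so $\delta(W,hW)\le2\eta$. Lemma 5 now gives $\delta(W,gW)\le4b\eta$ for all $g\in G$. By Lemma 6,
$$\min\big(f(r),1-f(r)\big)\le\gamma\big(f(r+2)-f(r)\big).$$
The right side is less than $1-f(r)$, so the minimum is $f(r)$. Hence $f(r)\le\gamma f(r+2)$ for all $r<k$. Iterating proves the claim. ∎

## 4. Rank bounds character ratios

Let $\pi$ be a unitary representation of a finite group, with normalized trace $\tau$. Let $x,y$ be independent, identically distributed group elements. Applying $|\tau(T)|^2\le\tau(T^*T)$ to $T=\mathbb E\,\pi(xgx^{-1})$ gives
$$|\tau(g)|^2\le\mathbb E\,\tau(yg^{-1}y^{-1}xgx^{-1}).\tag{3}$$

Suppose $s=\operatorname{supp}(g)<n/2$. The eigenvalue $\lambda$ of the largest eigenspace is Galois invariant, so it lies in $F$. In the formed case $\lambda\bar\lambda=1$, because that eigenspace cannot be totally isotropic. Put $g_0=\lambda^{-1}g$. Then $\operatorname{rank}(g_0-1)=s$, and $g_0$ is an isometry in the formed case.

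If $\operatorname{char}K=\ell>0$, then in this section $g$ is an $\ell'$-element and characters are Brauer characters.

**Lemma 8.** *Let $1\le b\le n/2-s-5$. There is a $b$-space $Y$ such that $g$ centralizes $Z_Y$ and, for every module $M$ and every form $B$ of rank $r$ on $Y$, the character of $M_B$ at $g$ has absolute value at most $Q^{-rs/2}\dim M_B$.*

*Proof.* There is a $g_0$-invariant decomposition $V=V'\oplus V''$ with $\dim V'\le2s$ and $g_0$ trivial on $V''$. In the formed case, take for $V'$ a nondegenerate subspace containing $\operatorname{im}(g_0-1)$, and $V''=V'^\perp$. In the linear case, use the rational canonical form.

Choose $Y$ inside $V''$, and a complement $V_0$ to $Y$ in $Y^\perp$ that contains $V'$. In the linear case, use the dual decomposition of $V^*$ for the second components. Then $g$ centralizes $Z_Y$ and normalizes $U_Y$, and $g_0-1$ has rank $s$ on $V_0$ (on each component).

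The group $\langle g\rangle U_Y$ acts on $M_B$, and its order is invertible in $K$. We may therefore lift $M_B$, if nonzero, to a unitary representation with normalized trace $\tau_B$. Applying (3) with $x,y$ uniform in $U_Y$ gives
$$|\tau_B(g)|^2\le\mathbb E_{u\in U_Y}\,\tau_B(g^{-1}ugu^{-1}).$$

Consider the formed case. For $u\in U_Y$, $y\in Y$ and singular $v\in V_0$,
$$u\rho(y,v)u^{-1}=\rho(y,v)\,\rho(y,A_uv).$$
Hence $u$ is conjugate in $U_Y$ to $\rho(y,A_uv)u$. Since singular vectors span $V_0$, it follows that $\tau_B(u)=0$ unless $A_u(V_0)\subseteq\operatorname{rad}B$. In the linear case, the same computation with $\rho(y,v)$ and with $\rho(v,y)$ gives this condition in both components.

For $c=g^{-1}ugu^{-1}$ we have $A_c=A_u(g_0-1)$, and $A_u$ is uniform in $\operatorname{Hom}(V_0,Y)$. So $A_c(V_0)\subseteq\operatorname{rad}B$ has probability $|F|^{-rs}$ in the formed case and $q^{-2rs}$ in the linear case. Both equal $Q^{-rs}$. ∎

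**Proposition 9.** *Let $M$ be irreducible with character $\varphi$ and $\operatorname{rk}M\ge k$. If $s=\operatorname{supp}(g)$ satisfies $k+3s\le n/2-3\log_2n$, then*
$$|\varphi(g)|/\varphi(1)\le(1+1/n)\,Q^{-ks/2}.$$

*Proof.* Take $b=\lfloor n/2\rfloor-s-5$. With $\gamma$ as in Proposition 7,
$$\gamma Q^s\le4n\,q^{k+3s+7-n/2}\le\frac1{4n}.$$
By Lemma 8 and Proposition 7,
$$\frac{|\varphi(g)|}{\varphi(1)}\le Q^{-ks/2}\Big(1+\sum_{j\ge1}\gamma^{\lceil j/2\rceil}Q^{js/2}\Big)\le Q^{-ks/2}\Big(1+2\sum_{i\ge1}(4n)^{-i}\Big).\qquad∎$$

## 5. Rank bounds degrees

Fix $k\ge1$. Let $N$ be the direct sum of the irreducible $KG$-modules of rank exactly $k$, one from each isomorphism class. For $H\le G$, let $\mathcal A(H)\subseteq\operatorname{End}N$ be the linear span of $H$.

For a form $B$ on $X$, let $e_B\in\mathcal A(Z_X)$ be the projection onto $N_B$. Let $e_X$ be the sum of the $e_B$ over forms of rank $k$. It commutes with $P_X$.

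**Lemma 10.** *Let $X$ be a $b$-space with $k\le b\le n/2-5$. Then:*

*(i) $\mathcal A(E_X)e_X\subseteq\mathcal A(R_X)$.*

*(ii) $\dim\mathcal A(R_X)e_B\le Q^{k(n-2k)+k}$ for every form $B$ of rank $k$ on $X$.*

*Proof.* Let $L\supseteq X$ be a $c$-space, and let $B'$ be a form on $L$ that occurs in $N$ and whose restriction $B$ to $X$ has rank $k$. Since $\operatorname{rank}B'\le k$, we have $L=X+\operatorname{rad}B'$. Thus $\operatorname{rad}B'$ consists of the vectors that are $B'$-orthogonal to $X$. Two consequences follow:

* $\operatorname{rad}B\subseteq\operatorname{rad}B'$.
* Among such forms, $B'$ is determined by its values on pairs with at least one entry in $X$.

(i) Since $e_X$ is an idempotent commuting with $E_X$, it suffices to treat a generator $\rho(v,w)$ of $E_X$. Choose $L$ containing $X$, $v$ and $w$. By the second consequence, each $N_{B'}$ as above is a full eigenspace of $Z_L\cap R_X$. Hence $e_{B'}\in\mathcal A(R_X)$. The operator $\rho(v,w)e_X$ is a linear combination of these $e_{B'}$.

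(ii) Write $X=X'\oplus\operatorname{rad}B$, where $X'$ is a $k$-space. Take a generator $\rho(x,v)$ of $R_X$, and write $x=x'+z$ accordingly. The first consequence, applied to some $L$ containing $X$ and $v$, gives $\rho(z,v)e_B=e_B$. Hence $\rho(x,v)e_B=\rho(x',v)e_B$, and likewise for generators $\rho(v,x)$.

So $\mathcal A(R_X)e_B$ is spanned by the operators $ue_B$ with $u\in R_X\cap U_{X'}$. The group $Z_{X'}$ acts by scalars on $N_B$, and the claim follows from (2). ∎

**Proposition 11.** *Let $1\le k\le n/2-3\log_2n$. Every irreducible $KG$-module $M$ of rank $k$ satisfies*
$$(\dim M)^2\le Q^{kn-k^2/4+O(1)}.$$
*For $K=\mathbb C$, the same bound holds for the sum of $(\dim M)^2$ over all such $M$.*

*Proof.* Let $b>k$ be least with $8b(2b+1)2^{k+2-b}\le1/100$. Then
$$b\le k+2\log_2(k+1)+O(1)\le n/2-5.$$
Let $Y$ be a $b$-space, $X$ a hyperplane of $Y$, and $\mathcal S=\mathcal A(P_Y)e_Y$. Summing over cosets of $E_Y$ and over forms on $Y$, we get from (2) and Lemma 10 that
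$$\begin{aligned}\log_Q\dim\mathcal S&\le(b^2+b)+\tfrac12b(b+1)+k(n-2k)+k\\&=kn-\tfrac12k^2+O(k\log(k+1))\ \le\ kn-\tfrac14k^2+O(1).\end{aligned}\tag{4}$$

We now show that every $g\in G$ is close to $\mathcal S$. Factor $g$ as in Lemma 5 and put
$$\tilde g=p_1(h_1e_X)\cdots p_m(h_me_X)\,p_{m+1}e_Y.$$
Since $R_X\le U_X\le P_Y$, Lemma 10(i) shows that $\tilde g\in\mathcal S$. By Proposition 7, on each irreducible summand $M$ of $N$, both $1-e_X$ and $1-e_Y$ have rank at most $8bq^{k+2-b}\dim M$. At most $2b+1$ projections were inserted, so
$$\operatorname{rank}\big((g-\tilde g)|_M\big)\le\tfrac1{100}\dim M.\tag{5}$$

*Arbitrary $K$.* Let $W$ be a $P_Y$-submodule of $M$. Then $\tilde gW\subseteq W$, so (5) gives $\delta(W,gW)\le\frac1{50}\dim M$. By Lemma 6, $W$ has dimension or codimension at most $\frac1{50}\dim M$.

Some $P_Y$-composition factor of $M$ therefore has dimension at least $0.96\dim M$. The central idempotent $e_Y$ acts on it as the identity, because $\ker e_Y|_M$ has dimension at most $\frac1{100}\dim M$. By Burnside's theorem, $(0.96\dim M)^2\le\dim\mathcal S$.

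*$K=\mathbb C$.* Put $\Delta=\sum_M(\dim M)^2$. Make each $M$ unitary, and give $\mathcal A(G)=\bigoplus_M\operatorname{End}M$ the inner product
$$\langle a,a'\rangle=\Delta^{-1}\sum_M\dim M\cdot\operatorname{tr}_M(aa'^*).$$
Each $g\in G$ is a unit vector. Schur orthogonality gives $\mathbb E_g|\langle a,g\rangle|^2=\|a\|^2/\Delta$. Hence the projection of $g$ to $\mathcal S$ has mean squared length $\dim\mathcal S/\Delta$.

The operator norm of $g-\tilde g$ is at most $2$, so (5) gives $\|g-\tilde g\|^2\le0.04$. Thus $\dim\mathcal S\ge0.96\,\Delta$.

In both cases, (4) finishes the proof. ∎

## 6. A bound for all complex characters

The rank cannot exceed $n/2$, so characters of nearly maximal degree need a separate argument. Here we borrow from [LT] the idea of bounding characters by revealing random conjugates one vector at a time. We need two tools.

**Scott's inequality** [Sc]. For $x_1,\dots,x_m\in\mathrm{GL}(V)$, let $d$ and $d'$ be the dimensions of $\sum_i\operatorname{im}(x_i-1)$ on $V$ and on $V^*$ respectively. Then
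$$\operatorname{rank}(x_1\cdots x_m-1)+\sum_i\operatorname{rank}(x_i-1)\ge d+d'.\tag{6}$$
For isometries, $d=d'$.

**Revealing a conjugate.** Let $w\in \mathrm{GL}(V)$ satisfy $\operatorname{rank}(w-1)=\sigma\le n/50$, and let $h\in G$ be uniform. Fix a basis of $\operatorname{im}(w-1)$ and reveal its images under $h$ one at a time. They form a basis of $\operatorname{im}(hwh^{-1}-1)$. In the linear case, afterwards reveal a second list in $V^*$ in the same way.

**(R)** Given the past, each new vector is uniform on a set of size at least $|F|^{n-\sigma-2}$.

Indeed, the new vector is uniform on an orbit of the stabilizer of the earlier ones. By [LT, Lemma 2.4], the pointwise stabilizer of a $j$-dimensional subspace, $j\le(n-3)/2$, has orbits of size at least $|F|^{n-j-2}$ outside that subspace. We lose at most a factor $2$ in passing from $\mathrm{SO}$ to $\Omega$. As $j\le\sigma-1$, this proves (R) for the first list.

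For the second list, choose $x\in V$ killed by the earlier functionals but not by the new one. The transvections $\rho(x,y)$, with $y$ killing $x$ and the first list, fix all earlier vectors. They move the new functional to at least $q^{n-\sigma-1}$ different functionals.

For several independent conjugates, we concatenate all the first lists and then all the second lists.

Put $k_0=\lfloor0.43n\rfloor$. For a nontrivial $\chi\in\operatorname{Irr}(G)$ of rank $k$, define
$$\theta_\chi=\begin{cases}(1+1/n)\,Q^{-k/2},&k\le k_0,\\ Q^{-n/2000}\,\chi(1)^{-1/n},&k>k_0.\end{cases}$$

**Proposition 12.** *(i) If $s=\operatorname{supp}(g)\le n/50$, then $|\chi(g)|/\chi(1)\le\theta_\chi^{\,s}$.*

*(ii) There is an absolute constant $C_1>0$ such that, for all real $t\ge n$,*
$$\sum_{\chi\ne1}\chi(1)^2\theta_\chi^{2t}\le Q^{C_1-(t-n)/2}.$$

*Proof.* (i) Assume $s\ge1$, and put $\tau=\chi/\chi(1)$ and $D=\log_Q\chi(1)$. Since $k_0+3s\le0.49n$, Proposition 9 settles the case $k\le k_0$. For $k>k_0$ it gives
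$$|\tau(g)|\le Q^{-(k_0-1)s/2}\le Q^{-(0.215n-1)s},$$
which suffices when $D\le0.214n^2$.

Suppose $D>0.214n^2$. Choose $m$ with $u=ms\in[0.28n,\,0.30n]$. Take $m$ uniform $G$-conjugates of $g_0$ and $m$ of $g_0^{-1}$, all independent, and let $P$ be the probability that their product is $1$. The scalars $\lambda^{\pm1}$ cancel, so Frobenius' formula gives
$$\chi(1)^2|\tau(g)|^{2m}\le|G|\,P.$$
By (6), the product can be $1$ only if $d+d'\le2u$.

Put $n'=n-s-2$. If a list of $2u$ vectors spans a space of dimension at most $a$, then at least $2u-a$ of its vectors fall in the span of their predecessors, and that span has dimension at most $a$. By (R), this has probability at most
$$2^{2u}|F|^{-(2u-a)(n'-a)}.$$
The same bound holds for the second list, conditionally on the first.

In the formed case take $a=u$. In the linear case take $a=u+z$ and $a=u-z$ for the two lists, sum over $|z|\le u$, and note that
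$$(u-z)(n'-u-z)+(u+z)(n'-u+z)=2u(n'-u)+2z^2.$$
In both cases $P\le Q^{-u(n'-u)+O(n)}$.

Write $u=xn$. Using $s\le0.02n$ and $2D(1-x)\ge0.428(1-x)n^2$, we obtain
$$\begin{aligned}\log_Q|\tau(g)|^{2m}&\le\big(\tfrac12-x(0.98-x)\big)n^2-2D+O(n)\\&\le-2Dx+(x^2-0.552x+0.072)n^2+O(n).\end{aligned}$$
The quadratic is at most $-0.0036$ on $[0.28,0.30]$. So the right side is at most
$$-2Dx-0.003n^2\le-2ms\,(D/n+n/200),$$
which proves (i).

(ii) First take $t=n$. By Proposition 11, the characters of rank at most $k_0$ contribute at most
$$e^2\sum_{k\ge1}Q^{-k^2/4+O(1)}=Q^{O(1)}.$$
Each other character contributes $Q^{-n^2/1000}$, and $|\operatorname{Irr}(G)|\le27.2\,q^n$ by [FG]. For $t>n$, use the bound $\theta_\chi\le Q^{-1/4}$, valid for all $\chi\neq1$. ∎

## 7. Proofs of the main results

Take $C=4C_1$.

**Proof of Theorem 1(a).** Let $\chi\neq1$. Proposition 12(ii) with $t=n+C$ gives $\theta_\chi\le\chi(1)^{-1/(n+C)}$. Now apply Proposition 12(i). ∎

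**Proof of Theorem 1(b).** By (a), we may assume $s>n/50$ and $\chi\ne1$. Put
$$\tau=\chi/\chi(1),\qquad\sigma=2\lfloor n/1000\rfloor,\qquad\theta=\chi(1)^{-s/(3n^2)}.$$
Choose $w\in G$ with $\operatorname{rank}(w-1)=\sigma$, for instance in a group $Z_X$. Let $x,y$ be independent uniform conjugates of $w$, and set
$$c=y\cdot g^{-1}y^{-1}g\cdot g^{-1}xg\cdot x^{-1}.$$
Then $\operatorname{rank}(c-1)\le4\sigma\le n/50$, so this rank equals $\operatorname{supp}(c)$. By (3) and part (a),
$$|\tau(g)|^2\le\mathbb E\,\theta^{\operatorname{rank}(c-1)}.$$

Reveal the list $v_1,\dots,v_{2\sigma}$ for $x$ and $y$. For the four factors of $c$, the number $d$ in (6) is the dimension of the span of all $v_i$ and $g^{-1}v_i$. Call $i$ *bad* if $v_i$ and $g^{-1}v_i$ are linearly dependent modulo the span of the earlier pairs.

Every nonzero pair $(a,a')$ satisfies $\dim\ker(ag^{-1}+a')\le n-s$. So at most $(|F|+1)|F|^{n-s+4\sigma}$ values of $v_i$ are bad. By (R), each index is bad with conditional probability at most
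$$|F|^{5\sigma+4-s}\le|F|^{4-s/2}.$$
The same holds for the second list in the linear case.

Let $J$ be the total number of bad indices. By (6), $\operatorname{rank}(c-1)\ge4\sigma-4J$ in the formed case, and $\operatorname{rank}(c-1)\ge4\sigma-2J$ in the linear case. Put $\beta=\theta^{-4}Q^{4-s/2}$. Then
$$|\tau(g)|^2\le\theta^{4\sigma}(1+\beta)^{2\sigma}\quad\text{or}\quad|\tau(g)|^2\le\theta^{4\sigma}(1+\sqrt\beta)^{4\sigma},$$
respectively. Since $\chi(1)\le Q^{n(n+1)/4}$, we have $\beta\le Q^{-s/7}$. Therefore, uniformly as $n\to\infty$,
$$|\tau(g)|^2\le(1+o(1))\,\chi(1)^{-(1/375-o(1))s/n}.$$
As $\chi(1)\ge2$ and $s/n>1/50$, this is at most $\chi(1)^{-s/(500n)}$ for large $n$. ∎

**Proof of Theorem 2.** The upper bound lemma of [DS], Fourier inversion and Proposition 12(i) give
$$4\|\nu-\mathrm{Unif}\|_{TV}^2\le\sum_{\chi\ne1}\chi(1)^2\theta_\chi^{2S},\qquad\big||G|\nu(h)-1\big|\le\sum_{\chi\ne1}\chi(1)^2\theta_\chi^{S}.$$
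Both upper bounds follow from Proposition 12(ii), with $t=S$ and $t=S/2$. The first is trivial when $S<n+C$.

For the lower bound, assume $S<n$. The product always has an eigenspace of dimension at least $n-S$, with eigenvalue in $F^\times$. For uniform $h\in G$ and fixed $\lambda\in F^\times$,
$$\mathbb E\,|\ker(h-\lambda)|\le\sum_{v\in V}|Gv|^{-1}\le q+1,$$
because $G$ has at most $q+1$ orbits on $V$. By Markov's inequality, $h$ has such an eigenspace with probability at most $(q+1)|F|^{1+S-n}\le q^{S+3-n}$. ∎

**Proof of Corollary 3.** If $n\ge n_0$ and $s\le n/50$, Theorem 2 gives a constant $c_\varepsilon$ with
$$\frac{n-c_\varepsilon}{s}\le t_{\rm mix}(\varepsilon)\le\Big\lceil\frac{n+c_\varepsilon}{s}\Big\rceil.$$
The upper bound passes to $G/Z(G)$. So does the lower bound, since the event used to prove it is invariant under $Z(G)$.

In all other cases $n/s$ is bounded. Then (1) gives $|\chi(g)|/\chi(1)\le\chi(1)^{-c'}$ with an absolute $c'>0$. The sum $\sum_\chi\chi(1)^{-2}$ is bounded over all finite quasisimple groups [LS2], and $\chi(1)\ge2$ for $\chi\ne1$. The upper bound lemma therefore gives $t_{\rm mix}(\varepsilon)=O_\varepsilon(1)$.

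Finally, conjugacy class walks on simple groups of Lie type of bounded rank have bounded mixing time [LT]. A sequence with diverging mixing time thus eventually consists of classical groups with $n/s\to\infty$, and cutoff follows. ∎

**Proof of Theorem 4.** We may assume $s\ge1$, $\alpha>0$ and $\varphi\ne1$. Put $k_1=\lfloor n/2-3s-3\log_2n\rfloor$, which is positive. Let $k$ be the rank of the module affording $\varphi$.

If $k\ge k_1$, Proposition 9 gives $|\varphi(g)|/\varphi(1)\le Q^{-(k_1-1)s/2}$. This suffices, because $2(k_1-1)\ge\alpha(n+1)$ and $\varphi(1)\le|G|^{1/2}\le Q^{n(n+1)/4}$.

If $k<k_1$, Proposition 9 gives $|\varphi(g)|/\varphi(1)\le\theta^s$, where $\theta=(1+1/n)Q^{-k/2}\le Q^{-1/4}$. Proposition 11 gives $\varphi(1)\theta^n\le Q^{O(1)}$. Hence
$$\theta\le\varphi(1)^{-1/(n+O(1))}\le\varphi(1)^{-\alpha/n}$$
for large $n$. ∎
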